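\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{\textbf{THEOREM}}[section]
\newtheorem{lemma}[theorem]{\textsc{Lemma}}
\newtheorem{proposition}[theorem]{\textsc{Proposition}}
\newtheorem{corollary}[theorem]{\textsc{Corollary}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\textsc{Definition}}
\newtheorem{question}[theorem]{\textsc{Question}}
\newtheorem{example}[theorem]{\textsc{Example}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Smoothing homeomorphisms together with their inverses]{Smoothing planar Sobolev homeomorphisms together with their inverses}
\author{Claude}
\date{Autonomous unpublished manuscript}

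\begin{abstract}
We prove that a $W^{1,p}$ homeomorphism between bounded planar domains, whose inverse belongs to $W^{1,q}$, can be approximated by diffeomorphisms so that the maps converge in $W^{1,p}$ and their inverses converge in $W^{1,q}$. The exponents are arbitrary and finite, and no regularity of the boundaries is assumed. This answers a question of Iwaniec, Kovalev and Onninen; the case $p=q=1$ is due to Pratelli. The same construction approximates elastic energies that blow up like a power of $|\log\det Df|$. As an application, the planar displacement problem for compressible neo-Hookean materials with smooth data has no Lavrentiev gap. The approximating maps are obtained from pairs of conjugate functions for a nonlinear elliptic equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The existence theory of nonlinear elasticity \cite{Ba1} produces minimizers in Sobolev spaces, while computations use smooth or piecewise affine deformations. It is not clear that the two classes give the same infimum. Mollification destroys injectivity, and the energy becomes infinite when the Jacobian degenerates. This led Ball \cite{Ba3}, \cite{Ba4}, who credits the question to Evans, to ask whether Sobolev homeomorphisms can be approximated by regular ones. A gap between the two infima is called a \emph{Lavrentiev gap}. Foss, Hrusa and Mizel \cite{FHM} showed that such gaps do occur in planar elasticity, for certain energies and boundary conditions.

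In the plane, approximation in the Sobolev norm is well understood. Iwaniec, Kovalev and Onninen \cite{IKO} proved that every $W^{1,p}$ homeomorphism, $1<p<\infty$, is a strong limit of diffeomorphisms. Hencl and Pratelli \cite{HP} treated $p=1$, and Iwaniec and Onninen \cite{IO} extended the result for $p>1$ to monotone maps. These theorems control how much the approximating maps stretch. They do not control how much they compress, and so they do not give convergence of elastic energies.

Compression of a map is stretching of its inverse. Accordingly, the following question was posed in \cite{IKO}: \emph{if $f\in W^{1,p}$ and $f^{-1}\in W^{1,q}$, are there diffeomorphisms $F_j$ with $F_j\to f$ in $W^{1,p}$ and $F_j^{-1}\to f^{-1}$ in $W^{1,q}$?} Daneri and Pratelli \cite{DP} gave a positive answer when $f$ is bi-Lipschitz, and Pratelli \cite{Pr} when $p=q=1$. The exponent $1$ is special, because a planar diffeomorphism and its inverse have the same total variation. To our knowledge the question has remained open for every pair $p,q>1$, including $p=q=2$. We answer it for all exponents, and we also obtain convergence of energies with logarithmic blow-up.

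Our construction resembles an idea from Rajala's uniformization of metric surfaces \cite{Ra}. He does not build his homeomorphism by hand. He solves a scalar elliptic problem for one coordinate $u$ and takes its conjugate function $v$ as the other. Injectivity of $(u,v)$ is then a conclusion, and the estimates come from the duality between $u$ and $v$.

We repair an approximation $g$ that compresses too much. We compose $g$ with a conjugate pair $\varphi=u+iv$, for a nonlinear equation designed from $Dg$. The equation forces an alternative at each point: either $\varphi\circ g$ is conformal there, or its singular values obey prescribed upper and lower bounds. The conformal points are harmless, since by the Calder\'on--Zygmund inequality only the anticonformal parts of the derivatives of the map and its inverse need to be estimated. Duality shows that $\varphi$ is close to the identity, with bounds that do not depend on the distortion of $g$.

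Since $g$ is smooth, we do not need the metric theory of \cite{Ra}, and we can write the conjugacy relation as a nonlinear Beltrami equation. The solvability of such equations goes back to Bojarski and Iwaniec, see \cite{Iw}, \cite{AIM}; for their regularity theory see \cite{ACFJK}. Beltrami equations have been used before to replace a sequence of maps by one whose derivatives lie in a given set, cf.\ \cite{AF}, \cite{FS}. What is new here is the choice of the equation, its stability, and the way it is localized.

\subsection{Definitions}

We identify $\R^2$ with $\C$. Throughout, $\Omega$ and $\Omega'$ are bounded domains, homeomorphisms are sense-preserving and onto, and diffeomorphisms are $C^\infty$ unless stated otherwise. If $B$ is a disk, $tB$ is the concentric disk with $t$ times the radius.

For a real $2\times2$ matrix $A$, we denote by $|A|$ the largest and by $\lambda(A)$ the smallest singular value. If $\det A>0$, the \emph{distortion} of $A$ is $K(A)=|A|/\lambda(A)$. Writing $Az=az+b\bar z$, we then have $|A|=|a|+|b|$ and $\lambda(A)=|a|-|b|$. In particular,
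\begin{equation}\label{almost}
|b|\le\delta|A|\quad\text{if } K(A)\le1+\delta,
\end{equation}
and
\begin{equation}\label{invdens}
K(A^{-1})=K(A),\qquad |A^{-1}|^q\det A=|A|\,\lambda(A)^{1-q}.
\end{equation}
We write $J_f=\det Df$.

\begin{definition}
Let $W$ be a continuous real function on $\{A:\det A>0\}$, and suppose that $C^{-1}W_0-C\le W\le C(1+W_0)$ for some $C\geq 1$. Let $1<p<\infty$. We say that $W$ has \emph{$p$-growth and bi-Sobolev type} if this holds with
$$
W_0(A)=|A|^p+|A^{-1}|^q\det A\quad\text{for some }1\le q<\infty,
$$
and \emph{$p$-growth and logarithmic type} if it holds with
$$
W_0(A)=|A|^p+|\log\det A|^\alpha\quad\text{for some }0<\alpha<\infty.
$$
\end{definition}

\subsection{Main Results}

Our first theorem answers the question of \cite{IKO}. We leave out the case $p=q=1$, which is treated in \cite{Pr}.

\begin{theorem}\label{main}
Let $1\le p,q<\infty$ and $\max\{p,q\}>1$. Suppose $f:\Omega\to\Omega'$ is a homeomorphism with $f\in W^{1,p}(\Omega)$ and $f^{-1}\in W^{1,q}(\Omega')$. Then there are diffeomorphisms $F_j:\Omega\to\Omega'$ such that
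$$
F_j\to f\ \text{ in }W^{1,p}(\Omega)\qquad\text{and}\qquad F_j^{-1}\to f^{-1}\ \text{ in }W^{1,q}(\Omega').
$$
Both sequences converge locally uniformly. Moreover, $F_j-f\in W^{1,p}_0(\Omega)$ and $F_j^{-1}-f^{-1}\in W_0^{1,q}(\Omega')$.
\end{theorem}

The second theorem assumes nothing about the derivative of the inverse.

\begin{theorem}\label{logthm}
Let $1<p<\infty$ and $\alpha>0$. Suppose $f:\Omega\to\Omega'$ is a homeomorphism in $W^{1,p}(\Omega)$, with $J_f>0$ almost everywhere and $|\log J_f|^\alpha\in L^1(\Omega)$. Then there are diffeomorphisms $F_j:\Omega\to\Omega'$ such that $F_j-f\in W^{1,p}_0(\Omega)$ and
\begin{equation}\label{logconv}
\sup_\Omega|F_j-f|+\int_\Omega|DF_j-Df|^p+\int_\Omega|\log J_{F_j}-\log J_f|^\alpha\to0.
\end{equation}
\end{theorem}

\begin{corollary}\label{energy}
Let $W$ have $p$-growth and be of bi-Sobolev or logarithmic type. Suppose $f:\Omega\to\Omega'$ is a $W^{1,p}$ homeomorphism with $J_f>0$ almost everywhere and $W(Df)\in L^1(\Omega)$. Then there are diffeomorphisms $F_j:\Omega\to\Omega'$ in $f+W^{1,p}_0(\Omega)$ such that $F_j\to f$ in $W^{1,p}$ and $W(DF_j)\to W(Df)$ in $L^1$.
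\end{corollary}

Minimizers of elastic energies are not known to be homeomorphisms in general. For smooth boundary data we can drop this assumption.

\begin{theorem}\label{lav}
Let $\Omega$ and $\Omega'$ have smooth boundaries, and let $f_0:\overline\Omega\to\overline{\Omega'}$ be a diffeomorphism. Let $W$ have $p$-growth and logarithmic type, $p\ge2$. Suppose $f\in f_0+W_0^{1,p}(\Omega)$ satisfies $J_f>0$ almost everywhere and $W(Df)\in L^1(\Omega)$. Then there are diffeomorphisms $F_j:\overline\Omega\to\overline{\Omega'}$, equal to $f_0$ near $\partial\Omega$, such that $F_j\to f$ in $W^{1,p}$ and $W(DF_j)\to W(Df)$ in $L^1$.

In particular, the infimum of $\int_\Omega W(Df)$ over all such $f$ equals the infimum over diffeomorphisms that agree with $f_0$ near $\partial\Omega$.
\end{theorem}

We do not settle the corresponding problem for $|A|^p+(\det A)^{-a}$; see Section \ref{remarks}.

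\subsection{Organization of the paper}

Section \ref{examples} contains examples, and Section \ref{fine} provides the initial approximations. We construct the conjugate pair in Section \ref{pair} and prove its stability in Section \ref{stab}. We use it to correct a diffeomorphism, first in a disk in Section \ref{local}, and then in the whole domain in Section \ref{global}. In Sections \ref{forward}--\ref{jac} we show that the corrected maps, their inverses and their Jacobians converge. This gives Theorems \ref{main} and \ref{logthm}. Corollary \ref{energy} and Theorem \ref{lav} are proved in Section \ref{lavsec}.

\section{Examples}\label{examples}

The first example shows that approximations in $W^{1,p}$ have to be corrected.

\begin{example}
Let $t_j=\exp(-e^j)$ and $g_j(z)=h_j(|z|)z/|z|$ in the unit disk, $j\ge4$. Here $h_j(0)=0$, and $h_j$ has slope $t_j$ on $[1/j,2/j]$, slope $2-t_j$ on $[2/j,3/j]$, and slope $1$ elsewhere. Since $|Dg_j|\le2$, we have $g_j\to\id$ in every $W^{1,p}$, $p<\infty$. On the annulus $1/j<|z|<2/j$ we have $\lambda(Dg_j)=t_j$ and $1/2\le|Dg_j|\le1$. By \eqref{invdens}, both $\int|Dg_j^{-1}|^q$ and $\int|\log J_{g_j}|^\alpha$ tend to infinity, for all $q>1$ and $\alpha>0$.
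\end{example}

\begin{example}
The compressible neo-Hookean energy density
$$
W(A)=\frac a2\big(\operatorname{tr}(A^TA)-2\big)-a\log\det A+\frac b2(\log\det A)^2,\qquad a>0,\ b\ge0,
$$
has $2$-growth and logarithmic type, with $\alpha=2$ if $b>0$ and $\alpha=1$ if $b=0$. So Theorem \ref{lav} applies to it. The density of the symmetric Dirichlet energy $\int_\Omega|Df|^2+\int_{\Omega'}|Df^{-1}|^2$ has bi-Sobolev type.
\end{example}

\section{Existence of fine approximations}\label{fine}

We use the following theorem as a black box.

\begin{theorem}[{\cite[Theorem 1.1]{IKO}}]\label{iko}
Let $1<p<\infty$, and let $h:U\to U'$ be a $W^{1,p}$ homeomorphism between bounded open sets in $\C$. There are diffeomorphisms $h_l:U\to U'$ converging to $h$ uniformly and in $W^{1,p}(U)$, such that $h_l-h$ belongs to $W^{1,p}_0(U)$ and tends to zero at $\partial U$. If $h$ is a diffeomorphism outside a compact subset of $U$, then one can take $h_l=h$ outside a compact subset of $U$.
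\end{theorem}

We need the error to decay at a prescribed rate near the boundary.

\begin{definition}\label{finedef}
A continuous map $f:\Omega\to\Omega'$ in $W^{1,p}(\Omega)$ is \emph{finely approximable} if for every continuous $\omega:\Omega\to(0,\infty)$ there is a diffeomorphism $g:\Omega\to\Omega'$ with
$$
\sup_\Omega\,\omega|g-f|\le1\qquad\text{and}\qquad\|\omega(Dg-Df)\|_{L^p(\Omega)}\le1.
$$
\end{definition}

\begin{lemma}\label{finelem}
Every $W^{1,p}$ homeomorphism $f:\Omega\to\Omega'$, $1<p<\infty$, is finely approximable.
\end{lemma}

\begin{proof}
Choose a smooth $t:\Omega\to(0,\infty)$ that tends to infinity at $\partial\Omega$ and has the integers as regular values. Apply Theorem \ref{iko} in each of the disjoint open sets $\{n-1<t<n\}\Subset\Omega$, and keep $f$ on the compact sets $\{t=n\}$. The result is a continuous bijection $\Omega\to\Omega'$ in $W^{1,p}_{\rm loc}$, hence a homeomorphism. It is a diffeomorphism off the sets $\{t=n\}$. Now apply the last part of Theorem \ref{iko} to this map in each set $\{|t-n|<1/2\}$. We obtain a diffeomorphism $g:\Omega\to\Omega'$. The errors in the individual steps can be made as small as we like, independently of each other.
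\end{proof}

\begin{remark}\label{nem}
Let $\Phi(x,A)$ be continuous on $\Omega\times\R^{2\times2}$, with $|\Phi(x,A)|\le a(x)(1+|A|)$ for a continuous function $a$. Then $A(\cdot)\mapsto\Phi(\cdot,A(\cdot))$ is continuous from $L^p(E)$ to $L^1(E)$ for every compact $E\subset\Omega$. Cover $\Omega$ by a locally finite family of compact sets and take $\omega$ large on each of them. In this way we can make $\int_\Omega|\Phi(x,Dg)-\Phi(x,Df)|$ arbitrarily small in Definition \ref{finedef}.
\end{remark}

We also record the form of the Calder\'on--Zygmund inequality that we need.

\begin{lemma}\label{cz}
For $1<s<\infty$ there are $\gamma_s>0$ and $C_s$ with the following property. Let $U$ be bounded and open, and suppose $y\in W^{1,s}(U,\C)$ satisfies $|y_{\bar z}|\le\gamma_s|Dy|+h$.
\begin{itemize}
\item[(i)] If $y\in W^{1,s}_0(U)$, then $\|Dy\|_{L^s(U)}\le C_s\|h\|_{L^s(U)}$.
\item[(ii)] If $U=B$ is a disk of radius $r$, then
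$$
\|Dy\|_{L^s(\frac12B)}\le C_s\big(\|h\|_{L^s(B)}+r^{-1}\|y\|_{L^s(B)}\big).
$$
\end{itemize}
\end{lemma}

\begin{proof}
The Beurling transform is bounded on $L^s$, so $\|Dy\|_s\le C\|y_{\bar z}\|_s$ on $W_0^{1,s}(U)$; see \cite[Chapter 4]{AIM}. For (i), absorb the term $C\gamma_s\|Dy\|_s$ into the left side. For (ii), apply the same inequality to $\zeta y$, where $\zeta$ is a cutoff function, and absorb $C\gamma_s\|\zeta Dy\|_s$.
\end{proof}

\section{Conjugate pair $\varphi=u+iv$}\label{pair}

In this section and the next, $\nu:\C\to\C$ is smooth and compactly supported in $B(0,5)$, with $\|\nu\|_\infty<1$. The function $\theta:\C\to[0,\infty)$ is Lipschitz and supported in $\overline B(0,2)$. We set $\kappa=(1+\|\nu\|_\infty)/2$ and, for $r\geq0$,
\begin{align}
\rho(w,r)&=\kappa\max\Big\{\frac12+\theta(w)-r,\ r-\frac32,\ 0\Big\},\label{rho}\\
m(w,r)&=\min\{|\nu(w)|r,\ \rho(w,r)\}.\label{em}
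\end{align}
For $\xi\in\C$, let $H(w,\xi)$ be the point of the closed disk $\{|z|\le\rho(w,|\xi|)\}$ nearest to $\nu(w)\xi$. Thus
\begin{equation}\label{form}
H(w,\xi)=t\,\nu(w)\xi\ \text{ for some }t\in[0,1],\qquad|H(w,\xi)|=m(w,|\xi|).
\end{equation}
Our equation is
\begin{equation}\label{eq}
\varphi_{\bar w}=H(w,\varphi_w).
\end{equation}

We first check that it is elliptic:
\begin{equation}\label{lip}
|H(w,\xi)-H(w,\xi')|\le\kappa|\xi-\xi'|.
\end{equation}
Indeed, $m(w,\cdot)$ is non-negative, $\kappa$-Lipschitz, and vanishes at $0$. Let $\xi,\xi'$ have moduli $r,r'$ and make an angle $\beta$, and let $m,m'$ be the corresponding values of $m(w,\cdot)$. The square of the left side of \eqref{lip} is
$$
(m-m')^2+2mm'(1-\cos\beta)\le\kappa^2\big((r-r')^2+2rr'(1-\cos\beta)\big).
$$
Next, the nearest point projection onto a disk centered at $0$ is $1$-Lipschitz both in the point and in the radius. So for some $L$ depending on $\nu$ and $\theta$,
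\begin{equation}\label{lipw}
|H(w,\xi)-H(w',\xi)|\le L|w-w'|(1+|\xi|).
\end{equation}

\begin{remark}\label{real}
Write $\varphi=u+iv$, and let $*$ be the rotation by $\pi/2$. By \eqref{lip}, equation \eqref{eq} can be solved for $\nabla v$ in the form $\nabla v=*\mathcal A(w,\nabla u)$, with $\mathcal A(w,\cdot)$ monotone; cf.\ \cite[Chapter 16]{AIM}. So $u$ solves $\operatorname{div}\mathcal A(w,\nabla u)=0$, and $v$ is its conjugate function. We will only compute with the complex form.
\end{remark}

We denote by $\mathcal C$ and $\mathcal S$ the Cauchy and Beurling transforms, so that $(\mathcal Ch)_{\bar w}=h$ and $(\mathcal Ch)_w=\mathcal Sh$.

\begin{proposition}\label{exist}
Equation \eqref{eq} has a solution $\varphi=\id+\mathcal Ch$, where $h$ is continuous and supported in $\supp\nu$. This solution is a $C^1$-diffeomorphism of $\C$.
\end{proposition}

\begin{proof}
Since $\mathcal S$ is an isometry of $L^2$, there is $s>2$ with $\kappa\|\mathcal S\|_{L^s\to L^s}<1$. By \eqref{lip}, the map $h\mapsto H(\cdot,1+\mathcal Sh)$ is a contraction of $L^s(\C)$. Its fixed point $h$ is supported in $\supp\nu$, and $\varphi=\id+\mathcal Ch$ solves \eqref{eq}. As $|\varphi_{\bar w}|\le\kappa|\varphi_w|$, the map $\varphi$ is the principal solution of a linear Beltrami equation with compactly supported coefficient. It is therefore a homeomorphism of $\C$, see \cite[Chapter 5]{AIM}.

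Let $\Delta_ah=h(\cdot+a)-h$, $|a|\le1$. By \eqref{lip} and \eqref{lipw},
$$
\|\Delta_ah\|_s\le\kappa\|\mathcal S\|_{L^s\to L^s}\|\Delta_ah\|_s+L|a|\,\big\|2+|\mathcal Sh|\big\|_{L^s(B(0,6))}.
$$
Hence $h$ and $\mathcal Sh$ belong to $W^{1,s}(\C)$. They are thus continuous, and $\varphi\in C^1$.

Since $J_\varphi\ge(1-\kappa^2)|\varphi_w|^2$, it remains to show that $\varphi_w$ has no zeros. In the open set where $|\varphi_w|<1/4$ we have $\rho(w,|\varphi_w|)\ge\kappa/4\ge|\nu\varphi_w|$, so \eqref{eq} reads $\varphi_{\bar w}=\nu\varphi_w$. There $\varphi$ is locally an injective holomorphic function of a smooth isothermal coordinate for $\nu$. So its Jacobian does not vanish.
\end{proof}

\section{Stability of $\varphi$}\label{stab}

Let $\varphi$ be as in Proposition \ref{exist}, and put $\psi=\varphi-\id$. It is essential that the estimates of this section depend neither on $\|\nu\|_\infty$ nor on the smoothness of $\nu$ and $\theta$.

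\begin{lemma}\label{dual}
We have
\begin{equation}\label{dualest}
\int_\C\min\{|\psi_w|,|\psi_w|^2\}\le32\int_\C\theta\qquad\text{and}\qquad\int_\C|\psi_{\bar w}|\le33\int_\C\theta.
\end{equation}
\end{lemma}

\begin{proof}
At a given point, write $r=|\varphi_w|$, $e=|\psi_w|$ and $m=|\psi_{\bar w}|$. Then $|r-1|\le e\le r+1$ and $m\le r$. We claim that
\begin{equation}\label{point}
e^2-m^2\ge\tfrac14\min\{e,e^2\}-8\theta.
\end{equation}
This is clear if $m=0$. If $m\le e-1/4$, then $e^2-m^2\ge e(e-m)\ge e/4$.

In the remaining case $m>0$ and $m>e-1/4>r-3/2$. So \eqref{rho} and \eqref{em} give
$$
m\le\tfrac12+\theta-r\le\theta+e-\tfrac12.
$$
It follows that $\theta>1/4$, and then that $r\le1/2+\theta\le3\theta$ and $e\le7\theta$. Hence
$$
e^2-m^2\ge(r-1)^2-r^2\ge-6\theta\ge\tfrac14e-8\theta.
$$
This proves \eqref{point}.

Since $\mathcal S$ is an isometry of $L^2$, we have $\int_\C(e^2-m^2)=0$. In the terms of Remark \ref{real}, this is the orthogonality of the gradient $\nabla u-(1,0)$ and the divergence free field $\mathcal A(w,\nabla u)-(1,0)$. Integrating \eqref{point} gives the first estimate. The second follows from the first, because \eqref{rho} implies
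$$
m\le\theta+\max\{e-\tfrac12,0\}\le\theta+\min\{e,e^2\}. \qedhere
$$
\end{proof}

\begin{lemma}\label{unif}
For every $\beta>0$ there is $\eta>0$, depending only on $\beta$, such that $\int\theta\le\eta$ implies $|\psi|\le\beta$ on $\overline B(0,6)$.
\end{lemma}

\begin{proof}
Otherwise there are data $\nu_j,\theta_j$ with $\int\theta_j\to0$, whose solutions satisfy $\sup_{\overline B(0,6)}|\psi_j|>\beta$. The Cauchy transform is bounded from $L^1$ to $L^1_{\rm loc}$. So Lemma \ref{dual} shows that $\psi_j\to0$ in $W^{1,1}_{\rm loc}(\C)$. By Fubini's theorem, a subsequence converges to zero locally uniformly on almost every horizontal and almost every vertical line.

Cover $\overline B(0,6)$ by finitely many closed rectangles $Q$ of diameter at most $\beta/2$ with sides on such lines. As $\varphi_j$ is a homeomorphism, $\varphi_j(Q)$ lies in the convex hull of $\varphi_j(\partial Q)$. Thus $\limsup_j\sup_Q|\psi_j|\le\beta/2$ for each $Q$, a contradiction.
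\end{proof}

Away from $\supp\theta$, the equation is the Cauchy--Riemann equation as long as $\varphi_w$ is close to $1$. The next lemma shows that a small solution never leaves this regime. It is similar in spirit to Savin's theorem on small perturbation solutions \cite{Sa}, but in the plane the argument principle suffices.

\begin{lemma}\label{holo}
If $|\psi|<1/16$ on $\overline B(0,6)$, then $\psi$ is holomorphic in the annulus $5/2<|w|<5$.
\end{lemma}

\begin{proof}
Fix $w_1$ in the annulus and let $D=B(w_1,1/2)$, so that $\theta=0$ on $D$. For $|c|=1/4$, set
$$
Q_c(w)=\psi(w)-\psi(w_1)-c(w-w_1).
$$
Since $H(w,1+c)=0$ on $D$, \eqref{lip} gives $|(Q_c)_{\bar w}|\le\kappa|(Q_c)_w|$. So $Q_c$ is quasiregular in $D$. On $\partial D$ we have $|\psi(w)-\psi(w_1)|<1/8=|c(w-w_1)|$, so $Q_c|\partial D$ winds once around $0$. Every zero of a non-constant quasiregular map is isolated and has positive index. Hence $w_1$ is the only zero of $Q_c$.

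It follows that $|\psi(w)-\psi(w_1)|/|w-w_1|$ never equals $1/4$ on the connected set $\overline D\setminus\{w_1\}$. It is less than $1/4$ on $\partial D$, and therefore everywhere. Thus $|\varphi_w(w_1)-1|\le1/4$, and \eqref{eq} gives $\psi_{\bar w}(w_1)=0$.
\end{proof}

\section{Correction in a disk}\label{local}

We now raise the smallest singular value of a diffeomorphism by about $\tau$, except at points where the new map is almost conformal. The cost is measured by $\tau\int|Dg|$.

\begin{proposition}\label{disk}
For every $0<\delta<1$ there is $\eta>0$ with the following property. Let $g:\Omega\to\Omega'$ be a diffeomorphism, let $B$ be a disk of radius $r_B$ with $\overline{5B}\subset\Omega'$, and let $\tau>0$ satisfy $\tau\int_\Omega|Dg|\le\eta r_B^2$. Then there is a diffeomorphism $\phi$ of $\C$, equal to the identity outside a compact subset of $4B$, such that $\phi$ and $F=\phi\circ g$ satisfy:
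\begin{itemize}
\item[(a)] $|\phi-\id|\le\delta r_B$;
\item[(b)] $|\{|D\phi-I|>\delta\}|\le C\delta^{-2}\tau\int_\Omega|Dg|$, where $C$ is absolute;
\item[(c)] $K(DF)\le(1+\delta)K(Dg)$ in $\Omega$;
\item[(d)] at every point of $\Omega$, either $K(DF)\le1+\delta$ or
$$
\tfrac15\big(\lambda(Dg)+\tau\chi_B\circ g\big)\le\lambda(DF)\le|DF|\le4|Dg|.
$$
\end{itemize}
If $\tau\le\inf_\Omega\lambda(Dg)$, one can take $\phi=\id$.
\end{proposition}

\begin{proof}
The last statement is obvious. After a translation and a dilation of the target, under which $\tau$ scales like $Dg$, we may assume that $B=B(0,1)$.

Choose smooth cutoff functions $0\le\zeta_1,\zeta_2\le1$ with compact supports in $2B$ and $5B$, equal to $1$ on $B$ and $4B$, respectively. Set
$$
\theta=\tau\zeta_1|Dg^{-1}|,\qquad\nu=\zeta_2\,\frac{(g^{-1})_{\bar w}}{(g^{-1})_w}.
$$
By \eqref{invdens} with $q=1$,
\begin{equation}\label{source}
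\int_\C\theta\le\tau\int_{\Omega'}|Dg^{-1}|=\tau\int_\Omega|Dg|\le\eta.
\end{equation}
Let $\varphi=\id+\psi$ be given by Proposition \ref{exist}.

We first compute the singular values of $A=D(\varphi\circ g)(x)$ at a point with $w=g(x)\in4B$. Write $\lambda=\lambda(Dg(x))$, $\Lambda=|Dg(x)|$, $n=|\nu(w)|$, $r=|\varphi_w(w)|$ and $m=|\varphi_{\bar w}(w)|$. By \eqref{form},
$$
Dg^{-1}(w)z=a(z+\nu\bar z),\qquad D\varphi(w)z=\varphi_w\,(z+t\nu\bar z),\qquad m=tnr,
$$
where $0\le t\le1$, $|a|(1+n)=1/\lambda$ and $|a|(1-n)=1/\Lambda$. The maps $z+\nu\bar z$ and $z+t\nu\bar z$ are symmetric, with common eigenvectors and with eigenvalues $1\pm n$ and $1\pm tn$. Hence
\begin{equation}\label{sing}
\lambda(A)=\frac{r(1+tn)}{|a|(1+n)}=(r+m)\lambda,\qquad|A|=\frac{r(1-tn)}{|a|(1-n)}=(r-m)\Lambda.
\end{equation}
In particular $K(A)\le K(Dg(x))$, and $K(A)=1$ if $m=nr$.

Suppose instead that $m<nr$. Then $m=\rho(w,r)$. The first term in \eqref{rho} gives
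$$
r+m\ge\kappa\big(\tfrac12+\theta\big)\ge\tfrac14(1+\theta).
$$
The second term gives $\kappa(r-3/2)\le m<nr$. Since $1-\kappa\le\kappa-n$, we get $(1-\kappa)r\le3/2$, and so
$$
r-m\le(1-\kappa)r+\tfrac32\le3.
$$
As $\theta(w)\lambda=\tau\zeta_1(w)$, we have proved that
\begin{equation}\label{exact}
K(A)=1\qquad\text{or}\qquad\tfrac14(\lambda+\tau\chi_B(w))\le\lambda(A)\le|A|\le3\Lambda.
\end{equation}

It remains to cut off and smooth $\varphi$. Let $0\le\zeta\le1$ be a fixed smooth function with compact support in $4B$ and $\zeta=1$ on $3B$. Put $\varphi_1=\id+\zeta\psi$. By \eqref{source}, Lemmas \ref{unif} and \ref{holo}, and Cauchy's estimates, we can choose $\eta=\eta(\delta)$ so that
$$
|\varphi_1-\id|\le\delta/2\ \text{ in }\C,\qquad|D\varphi_1-I|\le\delta/20\ \text{ in }\C\setminus3B.
$$
The map $\varphi_1$ is $C^1$, and $(D\varphi_1)^{-1}$ is bounded. Mollifying $\zeta\psi$ at a small enough scale, we obtain a smooth map $\phi$ that equals the identity outside a compact subset of $4B$ and satisfies (a), as well as
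\begin{equation}\label{err}
|D\phi\,(D\varphi)^{-1}-I|\le\delta/10\ \text{ in }3B,\qquad|D\phi-I|\le\delta/10\ \text{ in }\C\setminus3B.
\end{equation}
It is a proper local diffeomorphism of $\C$, hence a diffeomorphism.

Properties (c) and (d) follow from \eqref{sing}, \eqref{exact} and \eqref{err}. Finally, if $|D\phi-I|>\delta$ at a point, then $|\psi_w|+|\psi_{\bar w}|>\delta/2$ there, by \eqref{err}. So (b) follows from \eqref{dualest}, \eqref{source} and Chebyshev's inequality.
\end{proof}

\section{Correction in the whole domain}\label{global}

Theorems \ref{main} and \ref{logthm} are not affected by a dilation of the target. In Sections \ref{global}--\ref{jac} we therefore assume that $\diam\Omega'\le1$. We write $d(w)=\dist(w,\partial\Omega')$.

By the $5r$-covering lemma there are disks $B_i=B(w_i,r_i)$, $r_i=d(w_i)/20$, such that the disks $\frac1{10}B_i$ are disjoint and the disks $\frac12B_i$ cover $\Omega'$. In particular $\sum_ir_i^2<\infty$. If $10B_i$ meets $10B_l$, then $r_l\le3r_i$. It follows that the family $\{10B_i\}$ is locally finite in $\Omega'$, and that each member meets at most $N$ members, itself included. Here $N$ is an absolute constant. We color the indices with the colors $1,\dots,N$ so that disks $10B_i$ of the same color are disjoint.

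\begin{proposition}\label{whole}
Let $1<p<\infty$, $S>0$ and $0<\delta\le1/100$. There are $\epsilon_0\in(0,1)$ and $M\geq1$, depending only on $p,S,\delta$ and $|\Omega|$, with the following property. If $0<\epsilon\le\epsilon_0$ and $g:\Omega\to\Omega'$ is a diffeomorphism with $\|Dg\|_p\le S$, then there is a diffeomorphism $F:\Omega\to\Omega'$ such that:
\begin{itemize}
\item[(i)] $F\in W^{1,p}(\Omega)$ and $|F-g|\le\delta\,d\circ g$;
\item[(ii)] at every point, either $K(DF)\le1+\delta$ or
$$
5^{-N}\Big(\lambda(Dg)+\epsilon\Big(\frac{d\circ g}{21}\Big)^8\Big)\le\lambda(DF)\le|DF|\le4^N|Dg|;
$$
\item[(iii)] the set $E=\{|DF\,(Dg)^{-1}-I|>\delta\}$ satisfies $|g(E)\cap2B_i|\le M\epsilon r_i^8$ for every $i$;
\item[(iv)] if $\inf_\Omega\lambda(Dg)>0$, then $F=g$ outside a compact subset of $\Omega$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $0<\delta'\le\gamma_p$ with $(1+\delta')^N\le1+\delta$, and let $\eta$ correspond to $\delta'$ in Proposition \ref{disk}. Set
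$$
S'=|\Omega|^{1-1/p}(1+6C_p)^NS,\qquad\epsilon_0=\min\{1/2,\eta/S'\},\qquad\tau_i=\epsilon r_i^8.
$$
We define diffeomorphisms $g^0=g,g^1,\dots,g^N$ with $\|Dg^n\|_p\le(1+6C_p)^nS$.

Suppose $g^{n-1}$ is given. Then $\tau_i\int|Dg^{n-1}|\le\tau_iS'\le\eta r_i^2$. For each $i$ of color $n$, Proposition \ref{disk} applied to $g^{n-1}$, $B_i$, $\tau_i$ and $\delta'$ gives a map $\phi_i$. We take $\phi_i=\id$ whenever $\tau_i\le\inf\lambda(Dg^{n-1})$. Let $\phi^n$ equal $\phi_i$ on each of these disks $4B_i$, and the identity elsewhere. This is a diffeomorphism of $\Omega'$, and we put $g^n=\phi^n\circ g^{n-1}$.

On $U_i=(g^{n-1})^{-1}(4B_i)$, the map $y=g^n-g^{n-1}$ is smooth with compact support. By (d) and \eqref{almost},
$$
|y_{\bar z}|\le\delta'|Dg^n|+5|Dg^{n-1}|\le\delta'|Dy|+6|Dg^{n-1}|.
$$
Lemma \ref{cz}(i) gives $\|Dy\|_{L^p(U_i)}\le6C_p\|Dg^{n-1}\|_{L^p(U_i)}$. The sets $U_i$ are disjoint, so the bound for $\|Dg^n\|_p$ follows. We set $F=g^N$.

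By (a), $|\phi^n-\id|\le\delta'd/10$. Since $d$ is $1$-Lipschitz, we get $d\circ g^n\le2d\circ g$ and
\begin{equation}\label{move}
|g^n-g|\le N\delta'\,d\circ g\le\delta\,d\circ g\qquad\text{for all }n.
\end{equation}
This proves (i).

For (ii), fix $x$ and choose $i$ with $g(x)\in\frac12B_i$. Then $d(g(x))\le21r_i$, and $g^n(x)\in B_i$ for all $n$ by \eqref{move}. If the first alternative of (d) occurs at $x$ in some step, then $K(DF(x))\le(1+\delta')^N\le1+\delta$ by (c). Otherwise the second alternative holds in every step, and in the step corresponding to the color of $i$ it includes the term $\tau_i$. This gives (ii).

For (iii), let $x\in E$ and $g(x)\in2B_i$. There is a first $n$ such that $|D\phi^n(g^{n-1}(x))-I|>\delta'$. Let $E_n$ be the set of such points $x$ with a given $n$. On $E_n$ we have $J_{g^{n-1}}\ge(1-\delta')^{2N}J_g\ge J_g/2$, and $g^{n-1}(E_n)\subset3B_i$ by \eqref{move}. So (b) gives
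$$
|g(E_n)|\le2|g^{n-1}(E_n)|\le2C(\delta')^{-2}S'\sum_{l:\,4B_l\cap3B_i\ne\emptyset}\tau_l .
$$
The last sum is at most $3^8N\tau_i$. Summing over $n$ proves (iii).

Finally, $\tau_i\to0$. So if $\inf\lambda(Dg^{n-1})>0$, only finitely many $\phi_i$ of color $n$ differ from the identity, and $\inf\lambda(Dg^n)>0$. Now (iv) follows by induction.
\end{proof}

\section{Convergence of $F_j$}\label{forward}

In Sections \ref{forward}--\ref{jac} we assume that $1<p<\infty$, that $f\in W^{1,p}(\Omega)$ is finely approximable, and that
\begin{equation}\label{fd}
Df=0\quad\text{almost everywhere in }\Omega\setminus R,\qquad R=\{J_f>0\}.
\end{equation}
We do not yet assume that $f$ is injective. We fix $q\ge1$ and $\alpha>0$, and put
$$
\Theta(t)=\log^\alpha(e+1/t),\qquad t>0.
$$

The order of the following choices matters. First take $\delta_j\to0$ with $0<\delta_j\le1/100$, and let $M_j$ be the constant of Proposition \ref{whole} for $\delta_j$ and $S=\|Df\|_p+1$. Next choose admissible numbers $\epsilon_j$ so small that
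\begin{equation}\label{eps}
M_j\epsilon_j^{1/4}\to0,
\end{equation}
and set $\sigma_j=\epsilon_j(d\circ f)^8$. Finally choose diffeomorphisms $g_j:\Omega\to\Omega'$ with
$$
|g_j-f|\le\delta_j\,d\circ f,\qquad\|Dg_j-Df\|_p\le1/j,
$$
and
\begin{equation}\label{nemj}
\int_\Omega|\Phi(x,Dg_j)-\Phi(x,Df)|\le1/j
\end{equation}
for both of the functions
$$
\Phi(x,A)=|A|\big(\lambda(A)+\sigma_j(x)\big)^{1-q},\qquad\Phi(x,A)=\Theta\big(|\det A|+\sigma_j(x)\big).
$$
This is possible by Remark \ref{nem}.

Let $F_j$ and $E_j$ be given by Proposition \ref{whole} for $g_j$, $\delta_j$ and $\epsilon_j$. Then
\begin{equation}\label{close}
|F_j-f|\le3\delta_j\,d\circ f\le4\delta_j\,d\circ F_j.
\end{equation}
So $F_j\to f$ uniformly. Also, $F_j-f$ tends to zero at $\partial\Omega$, and hence belongs to $W_0^{1,p}(\Omega)$. With $c_0=5^{-N}22^{-8}$, we define
$$
T_j=\big\{\lambda(DF_j)\ge c_0(\lambda(Dg_j)+\sigma_j)\ \text{ and }\ |DF_j|\le4^N|Dg_j|\big\}.
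$$
By Proposition \ref{whole}(ii),
\begin{equation}\label{offT}
K(DF_j)\le1+\delta_j\quad\text{in }\Omega\setminus T_j.
\end{equation}

\begin{proposition}\label{fwd}
We have $|R\setminus T_j|\to0$, and $DF_j\to Df$ in $L^p(\Omega)$.
\end{proposition}

\begin{proof}
By Proposition \ref{whole}(iii) and \eqref{eps},
$$
\int_{E_j}J_{g_j}=|g_j(E_j)|\le M_j\epsilon_j\sum_ir_i^8\to0.
$$
Since $J_{g_j}\to J_f$ in measure, it follows that $|E_j\cap R|\to0$. Outside $E_j$ we have $|DF_j-Dg_j|\le\delta_j|Dg_j|$. So $DF_j\to Df$ in measure on $R$. As $c_0<1<4^N$ and $\sigma_j\to0$, we get $|R\setminus T_j|\to0$.

The functions $\chi_{T_j}|DF_j|$ are bounded by $4^N|Dg_j|$. These bounds converge in $L^p$, and their limit vanishes outside $R$ by \eqref{fd}. Thus $\chi_{T_j}DF_j\to Df$ in $L^p(\Omega)$. By \eqref{offT} and \eqref{almost}, the map $y=F_j-f$ satisfies
$$
|y_{\bar z}|\le\delta_j|Dy|+\delta_j|Df|+|\chi_{T_j}DF_j-Df|.
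$$
Lemma \ref{cz}(i) applies for large $j$ and gives the claim.
\end{proof}

\section{Convergence of $F_j^{-1}$}\label{inverse}

Here we prove Theorem \ref{main}. Its statement is symmetric in $f$ and $f^{-1}$, so we may assume that $p>1$.

We use two known facts about a planar homeomorphism $f$ with $f,f^{-1}\in W^{1,1}_{\rm loc}$. Both maps are differentiable almost everywhere, by the Gehring--Lehto theorem. Both also have finite distortion, meaning that the derivative vanishes almost everywhere on the zero set of the Jacobian; see \cite{HMPS}, \cite{HK}. So \eqref{fd} holds, and by Lemma \ref{finelem} we can use the maps $F_j$ of Section \ref{forward}. We write $G_j=F_j^{-1}$.

We may take $R$ to be the set of points where $f$ is differentiable with positive Jacobian. Then $f(R)$ is the corresponding set for $f^{-1}$. Hence $Df^{-1}\circ f=(Df)^{-1}$ on $R$, and $Df^{-1}=0$ almost everywhere outside $f(R)$. The area formula holds on $R$. By \eqref{invdens}, the function $b=\chi_R|Df|\lambda(Df)^{1-q}$ satisfies
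\begin{equation}\label{bint}
\int_\Omega b=\int_{\Omega'}|Df^{-1}|^q<\infty.
\end{equation}

\begin{lemma}\label{tame}
We have $\chi_{F_j(T_j)}DG_j\to Df^{-1}$ in $L^q(\Omega')$, and $DG_j\to Df^{-1}$ in $L^1(\Omega')$.
\end{lemma}

The second claim is in essence contained in \cite{Pr}.

\begin{proof}
By \eqref{nemj}, \eqref{fd} and dominated convergence,
$$
b_j:=|Dg_j|\big(\lambda(Dg_j)+\sigma_j\big)^{1-q}\to b\quad\text{in }L^1(\Omega).
$$
Let $P$ be a continuous matrix field with compact support in $\Omega'$. A change of variables gives
\begin{multline}\label{test}
\int_{\Omega'}\big(|\chi_{F_j(T_j)}DG_j-P|^q-|P|^q\big)\\
=\int_\Omega\chi_{T_j}\big(|(DF_j)^{-1}-P\circ F_j|^q-|P\circ F_j|^q\big)J_{F_j}.
\end{multline}
By \eqref{invdens} and the definition of $T_j$, the absolute value of the last integrand is at most
$$
C\chi_{T_j}\big(|DF_j|+|DF_j|\lambda(DF_j)^{1-q}\big)\le C'\big(|Dg_j|+b_j\big),
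$$
with constants depending on $P$ and $q$. The right side converges in $L^1$, and its limit vanishes outside $R$. On $R$, the integrand converges in measure by Proposition \ref{fwd}. Therefore \eqref{test} tends to
$$
\int_R\big(|(Df)^{-1}-P\circ f|^q-|P\circ f|^q\big)J_f=\int_{\Omega'}\big(|Df^{-1}-P|^q-|P|^q\big).
$$
It follows that
$$
\limsup_{j\to\infty}\|\chi_{F_j(T_j)}DG_j-Df^{-1}\|_q\le2\|Df^{-1}-P\|_q,
$$
and the right side can be made arbitrarily small.

For the second claim, repeat the argument with $q=1$ and with $\Omega$ in place of $T_j$. The integrand is then bounded by $|DF_j|$, which converges to $|Df|$ in $L^1$ by Proposition \ref{fwd}.
\end{proof}

\begin{lemma}\label{hardy}
We have $G_j\to f^{-1}$ locally uniformly, and $(G_j-f^{-1})/d\to0$ in $L^q(\Omega')$.
\end{lemma}

\begin{proof}
By \eqref{close}, $G_j(w)=f^{-1}(w')$ for a point $w'$ with $|w'-w|\le4\delta_jd(w)$. This gives the first claim. It also shows that $|G_j-f^{-1}|\le\diam f^{-1}(2B_i)$ on $B_i$.

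Since $f^{-1}$ is a homeomorphism, this diameter is at most the length of the image of the circle $\partial(tB_i)$, for every $2<t<3$. Integration over $t$ gives
$$
\diam f^{-1}(2B_i)\le\frac1{r_i}\int_{3B_i}|Df^{-1}|.
$$
By H\"older's inequality,
$$
\int_{B_i}\frac{|G_j-f^{-1}|^q}{d^q}\le C\int_{3B_i}|Df^{-1}|^q.
$$
The right side is summable over $i$, and the left side tends to zero for each $i$. Dominated convergence for series gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The claims about $F_j$ were proved in Section \ref{forward}. Let $y=G_j-f^{-1}$. If $q=1$, then $Dy\to0$ in $L^1$ by Lemma \ref{tame}. Let $q>1$. By \eqref{offT}, \eqref{invdens} and \eqref{almost},
$$
|y_{\bar w}|\le\delta_j|Dy|+h_j,\qquad h_j=\delta_j|Df^{-1}|+|\chi_{F_j(T_j)}DG_j-Df^{-1}|.
$$
As $G_j$ is smooth, $y\in W^{1,q}(B_i)$ for every $i$. For large $j$ we apply Lemma \ref{cz}(ii) in each $B_i$ and sum over $i$:
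$$
\int_{\Omega'}|Dy|^q\le C\int_{\Omega'}h_j^q+C\int_{\Omega'}\frac{|y|^q}{d^q}.
$$
Both terms tend to zero, by Lemmas \ref{tame} and \ref{hardy}. We discard the finitely many $j$ for which the estimate does not apply.

Finally, for every $q\ge1$, the conditions $y\in W^{1,q}(\Omega')$ and $y/d\in L^q(\Omega')$ imply that $y\in W^{1,q}_0(\Omega')$. To see this, multiply $y$ by $\min\{1,\max\{kd-1,0\}\}$ and let $k\to\infty$.
\end{proof}

\section{Convergence of the Jacobians}\label{jac}

We return to the assumptions of Section \ref{forward}. Theorem \ref{logthm} follows from Lemma \ref{finelem} and the next proposition.

\begin{proposition}\label{logprop}
Suppose $f$ is finely approximable, $J_f>0$ almost everywhere, and $|\log J_f|^\alpha\in L^1(\Omega)$. Then the maps $F_j$ satisfy \eqref{logconv}.
\end{proposition}

\begin{proof}
We have $|\log J_{F_j}|^\alpha\le\Theta(J_{F_j})+C|DF_j|^p$. By Proposition \ref{fwd} and Vitali's theorem, it suffices to show that the functions $\Theta(J_{F_j})$ are uniformly integrable for large $j$. Constants $C$ below do not depend on $i$ or $j$.

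Fix $i$ and $j$ with $\delta_j\le\gamma_4$. Write $\tau=\epsilon_jr_i^8$, $F=F_j$, $g=g_j$, $G=F^{-1}$ and $U=G(\frac12B_i)$. If $F(x)\in B_i$, then $f(x)$ and $g(x)$ lie in $2B_i$, by \eqref{close} and Proposition \ref{whole}(i). In particular
\begin{equation}\label{comp}
\tau\le\sigma_j\le22^8\tau\quad\text{in }G(B_i).
\end{equation}
By the definition of $T_j$ and \eqref{offT}, we have $|G_{\bar w}|\le\delta_j|DG|+(c_0\tau)^{-1}$ in $B_i$. Since $G$ takes values in the bounded set $\Omega$, and $\tau\le r_i\le1$, Lemma \ref{cz}(ii) with $s=4$ gives
\begin{equation}\label{poly}
\int_U\frac1{J_F}=\int_{\frac12B_i}J_G^2\le\int_{\frac12B_i}|DG|^4\le C\tau^{-4}.
\end{equation}

We divide $U$ into four parts.

(1) Suppose $J_F<\tau^{10}$. Then $\Theta(J_F)\le CJ_F^{-1/2}\le C\tau^5/J_F$. By \eqref{poly}, the integral of $\Theta(J_F)$ over this part is at most $C\tau$.

(2) Suppose $J_F\ge\tau^{10}$, $J_g\ge\tau^{1/2}$ and $x\in E_j$. By Proposition \ref{whole}(iii), this part has measure at most $M_j\tau^{1/2}$. On it, $\Theta(J_F)\le\Theta(\tau^{10})\le C\tau^{-1/4}$. So the integral is at most $CM_j\tau^{1/4}$.

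(3) Suppose $J_F\ge\tau^{10}$, $J_g\ge\tau^{1/2}$ and $x\notin E_j$. Then $J_F\ge J_g/2\ge(J_g+\sigma_j)/C$ by \eqref{comp}. Hence $\Theta(J_F)\le C\Theta(J_g+\sigma_j)$.

(4) Suppose $J_F\ge\tau^{10}$ and $J_g<\tau^{1/2}$. Then $J_g+\sigma_j\le C\tau^{1/2}$. Since $\Theta$ is a power of a logarithm,
$$
\Theta(J_F)\le\Theta(\tau^{10})\le C\Theta(\tau^{1/2})\le C\Theta(J_g+\sigma_j).
$$

As $i$ varies, the sets $U$ cover $\Omega$. We conclude that
$$
\Theta(J_{F_j})\le C\Theta(J_{g_j}+\sigma_j)+k_j,\qquad\|k_j\|_{L^1(\Omega)}\le CM_j\epsilon_j^{1/4}\sum_ir_i^2.
$$
By \eqref{eps}, $k_j\to0$ in $L^1$. By \eqref{nemj} and dominated convergence, $\Theta(J_{g_j}+\sigma_j)\to\Theta(J_f)$ in $L^1$. Uniform integrability follows.
\end{proof}

\section{Absence of a Lavrentiev gap}\label{lavsec}

\begin{proof}[Proof of Corollary \ref{energy}]
By Vitali's theorem, it is enough to find diffeomorphisms $F_j\in f+W_0^{1,p}$ converging to $f$ in $W^{1,p}$, for which $W_0(DF_j)$ is uniformly integrable. For the logarithmic type, Theorem \ref{logthm} gives these.

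Consider the bi-Sobolev type. The map $f$ has finite distortion, so $f^{-1}\in W^{1,1}_{\rm loc}$ by a theorem of Hencl and Koskela, see \cite{HK}. The identity in \eqref{bint} then shows that $f^{-1}\in W^{1,q}$. Let $F_j$ be given by Theorem \ref{main}. The non-negative functions $|(DF_j)^{-1}|^qJ_{F_j}$ converge in measure to $|(Df)^{-1}|^qJ_f$. Their integrals equal $\|DF_j^{-1}\|_q^q$, and so converge to the integral of the limit. Hence they converge in $L^1$.
\end{proof}

For Theorem \ref{lav} we need one more known result. A continuous surjection between compact sets is \emph{monotone} if all of its fibers are connected.

\begin{theorem}[\cite{IO}]\label{io}
Let $\Omega$ and $\Omega'$ be Lipschitz domains of the same connectivity, and let $1<p<\infty$. Suppose $f:\overline\Omega\to\overline{\Omega'}$ is monotone, belongs to $W^{1,p}(\Omega)$, and maps $\partial\Omega$ homeomorphically onto $\partial\Omega'$. Then $f$ is a limit, uniformly and in $W^{1,p}$, of homeomorphisms $\overline\Omega\to\overline{\Omega'}$ that agree with $f$ on $\partial\Omega$.
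\end{theorem}

\begin{proof}[Proof of Theorem \ref{lav}]
Extend $f_0$ to a diffeomorphism near the closure of a domain $\Omega_1\Supset\Omega$, and extend $f$ by $f_0$ outside $\Omega$. A $W^{1,2}$ map with positive Jacobian is continuous, by a theorem of Vodop'yanov and Gol'dshtein, see \cite{HK}.

We first recall why $f:\overline\Omega\to\overline{\Omega'}$ is monotone; the argument is that of Ball \cite{Ba2}. Let $D$ be a disk whose closure misses $f_0(\partial\Omega_1)$, and let $U\subset\Omega_1$ be a component of $f^{-1}(D)$. For every $\zeta\in C_c(D)$,
$$
\int_U(\zeta\circ f)J_f=\deg(f,U,D)\int_D\zeta,
$$
so the degree is positive. These degrees add up to $1$ if $D\subset f_0(\Omega_1)$. Then $f^{-1}(D)$ is non-empty and connected. Shrinking $D$, we see that the fiber over each $w\in f_0(\Omega_1)$ is a continuum.

If $w$ lies in the collar $f_0(\Omega_1)\setminus\overline{\Omega'}$, then $f_0^{-1}(w)$ is an isolated point of the fiber, and so it is the whole fiber. Thus the connected set $f(\overline\Omega)$ avoids the collar. It contains $\partial\Omega'$, so it lies in $\overline{\Omega'}$. The fibers over $\overline{\Omega'}$ lie in $\overline\Omega$. This proves monotonicity. Let $h_l\to f$ be the homeomorphisms of Theorem \ref{io}, also extended by $f_0$.

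Next we move the non-smooth part away from the boundary. Let $X_t$ be the flow of a smooth, compactly supported vector field that points into $\Omega$ along $\partial\Omega$. Let $Y_t=f_0\circ X_t\circ f_0^{-1}$. For small $t>0$, define on $\Omega$
$$
f^t=Y_t\circ f\circ X_t^{-1},\qquad h_l^t=Y_t\circ h_l\circ X_t^{-1}.
$$
These maps take $\Omega$ into $\Omega'$, and equal $f_0$ outside the compact set $X_t(\overline\Omega)\subset\Omega$. As $t\to0$, both $X_t$ and $Y_t$ tend to the identity in $C^1$. Hence $f^t\to f$ uniformly and in $W^{1,p}$, and the functions $|\log J_{f^t}|^\alpha$ are uniformly integrable. So $f^t\to f$ in the sense of \eqref{logconv}.

Fix $t$ and an open set $O$ with $X_t(\overline\Omega)\subset O\Subset\Omega$. The homeomorphisms $h^t_l$ converge to $f^t$ uniformly and in $W^{1,p}$. Apply the last part of Theorem \ref{iko} to them in $O$. We see that $f^t$ is a limit, in the same sense, of diffeomorphisms equal to $f_0$ outside $O$. Thus $f^t$ is finely approximable, and the maps $g_j$ of Section \ref{forward} can be taken equal to $f_0$ outside $O$. They satisfy $\inf\lambda(Dg_j)>0$.

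By Proposition \ref{whole}(iv), the corrected maps $F_j$ equal $f_0$ near $\partial\Omega$. By Proposition \ref{logprop}, they converge to $f^t$ in the sense of \eqref{logconv}. A diagonal sequence converges to $f$ in the same sense. Vitali's theorem then gives $W(DF_j)\to W(Df)$ in $L^1$.
\end{proof}

\section{Concluding remarks}\label{remarks}

Equation \eqref{eq} bounds the smallest singular value from below and the largest from above. It does not bound their product from below by a multiple of $J_g$. The corrected Jacobian may drop from $|Dg|\lambda(Dg)$ to about $\lambda(Dg)^2$, or further at conformal points. Bi-Sobolev energies and logarithms tolerate this loss. Negative powers of the Jacobian do not, and part (4) of the proof of Proposition \ref{logprop} fails for them. So our results leave the following case of Ball's problem open.

\begin{question}
Does Corollary \ref{energy} hold for $W(A)=|A|^p+(\det A)^{-a}$, $a>0$?
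\end{question}

Similarly, our energies may grow at most like $(\det A)^{p/2}$ along large conformal matrices. Both restrictions are related to the incompressible case.

\begin{question}
Is every area-preserving planar $W^{1,p}$ homeomorphism a $W^{1,p}$ limit of area-preserving diffeomorphisms?
\end{question}

\end{document}
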